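\documentclass[11pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\fc{f_{\mathrm{circ}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{An exact solution of the no-four-on-a-circle problem\\ for large grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
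\maketitle

\begin{abstract}
How many points of the $n\times n$ grid can be chosen if no four of them may lie on a circle or a line? This question of Erdős and Purdy goes back at least to 1981, and the answer was known to lie between $(2-o(1))n$ and $(5n-3)/2$. We prove that it is exactly $\lfloor (5n-3)/2\rfloor$ for every sufficiently large $n$. The construction packs Minkowski sums of small configurations according to a block-uniform distribution, and completes the packing by absorption and random switchings.\\
MSC 2020: 52C10, 05D40.
\end{abstract}

\section{Introduction}

Dudeney's no-three-in-line problem \cite{Dud} started a family of questions about large subsets of the $n\times n$ grid that avoid a given degeneracy; see \cite[Section 10.1]{BMP}. If $k+1$ collinear points are forbidden, the rows give the upper bound $kn$. Kovács, Nagy and Szabó \cite{KNS} showed that this bound is attained when $C\log n\le k\le n$. They used a random construction whose density is constant on blocks and is arranged to relieve the long diagonals. Their theorem was extended to $k\ge 10^{37}$ by Grebennikov and Kwan \cite{GK}, and to all $k\ge3$ and large $n$ by Ghosal, Goenka, Grebennikov, Keevash, Kwan and Pham \cite{six}. For $k=2$, the lower bound $(3/2-o(1))n$ of \cite{HJSW} has very recently been improved (see \cite{Pre} and the work reported there). That case remains open, and we do not advance it.

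Our subject is the companion problem of Erdős and Purdy \cite[F3]{Guy}, in which circles are restricted as well as lines.

\begin{defi}
Let $\fc(n)$ be the largest size of a subset of the $n\times n$ grid with no four points on a circle or a line.
\end{defi}

Thiele \cite{Thesis,Thiele} proved that $n/4<\fc(n)\le(5n-3)/2$. Three decades later, the lower bound was raised to $7n/12$ by Ghosal, Goenka and Keevash \cite{GGK}, to $n-o(n)$ by Dong and Xu \cite{DX}, and to $2n-o(n)$ in \cite{six}. Computer experiments reported in \cite{six} weakly suggested that $\fc(n)/n$ tends to a limit strictly between $2$ and $5/2$. We show that Thiele's upper bound is in fact exact.

\begin{theorem}\label{main}
There is an $n_0$ such that for every $n\ge n_0$,
\[
\fc(n)=\left\lfloor\frac{5n-3}{2}\right\rfloor .
\]
\end{theorem}

The upper bound uses only isosceles trapezia, so two variants of the problem are settled as well.

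\begin{cor}
For $n\ge n_0$, the maximum is still $\lfloor(5n-3)/2\rfloor$ if four collinear points are allowed, or if only isosceles trapezia (including rectangles) are forbidden.
\end{cor}

\paragraph{Outline}
Almost all concyclic quadruples in the grid consist of two parallel pairs with a common perpendicular bisector. As in \cite{six}, we treat the directions of small modulus by a hypergraph matching, and the other directions by deletion. The obstacle is that $5n/2$ points must form many pairs in several directions, and each pair needs a bisector of its own. A bisector depends on two points, so it cannot be allotted to a single point in a matching.

We therefore place the points in groups of bounded size, so that each line of small modulus meets at most one group. Most groups are Minkowski sums, with one summand for each pair of perpendicular crowded directions. The $5\times5$ block pattern of \cite{KNS} leaves enough room for them on the oblique lines and bisectors. This gives $(5/2-o(1))n$ points.

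Equality requires all rows and columns, and all but at most one of the horizontal and of the vertical bisectors, to be used. We arrange this on each coordinate axis separately. A periodic pattern covers the ends of the axis, and the freedom to put either two or three points in a column absorbs what the matching leaves over. The resulting one-dimensional pieces are then paired up by switchings in the style of Luria and Simkin \cite{LS} and of \cite{six}.

Section~\ref{sec:prelim} contains the counting and probabilistic tools. Theorem~\ref{main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:end} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Intervals consist of integers, and the grid is $\cG=[0,n-1]^2$. A \emph{direction} is a primitive integer vector $v$, taken up to sign. Its \emph{modulus} $\|v\|$ is the larger absolute value of its coordinates. There are $O(k)$ directions of modulus $k$. We write $\|ab\|$ for the modulus of the line through two grid points $a,b$. A line is \emph{oblique} if it is neither horizontal nor vertical.

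Four distinct points form a \emph{cyclic} quadruple if they lie on a circle or a line. A cyclic quadruple is a \emph{trapezium} of direction $v$, and of modulus $\|v\|$, if it splits into two pairs parallel to $v$. Then either all four points are collinear, or the two pairs have the same perpendicular bisector. A trapezium of horizontal or vertical direction is \emph{axial}. If $\{a,b,z,s\}$ is cyclic and the lines $ab$ and $zs$ cross at $o$, the intersecting chords theorem gives
\begin{equation}\label{eq:chords}
\langle a-o,b-o\rangle=\langle z-o,s-o\rangle .
\end{equation}

Implied constants are absolute, except in $O_*(\cdot)$, where they may depend on any fixed parameters. The notation $o(\cdot)$ refers to $n\to\infty$ with all parameters fixed. We put $\kappa=1/50$.

\subsection{Tools}

\subsubsection{Counting cyclic quadruples}

A circle contains $n^{o(1)}$ points of $\cG$ (see \cite[Lemma 3.1]{GGK}). By Jarník's theorem on convex curves \cite{Jar}, a conic containing no line has $O(n^{2/3})$ points in $\cG$. We also need the following consequence of the work of Huxley and Konyagin \cite{HK}, derived with a power saving in \cite[Section 4]{GGK}.

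\begin{theorem}\label{thm:HK}
The grid $\cG$ contains $o(n^5)$ cyclic quadruples that are not trapezia.
\end{theorem}

\begin{lemma}[Sliding]\label{lem:slide}
Suppose that one, two or three of four points have fixed abscissae and a common variable ordinate $y$, and that the others are fixed. Then at most two values of $y$ give a non-axial cyclic quadruple. The same holds with the axes interchanged.
\end{lemma}

\begin{proof}
If one point moves, its vertical line meets the circle or line through the others at most twice, unless all four points lie on that vertical line. If three points move, every cyclic position is axial. The same is true if two points move and the fixed pair is horizontal. In the remaining case, let $(m,1)$ be parallel to the fixed pair. The two sides of \eqref{eq:chords} are polynomials of degree at most two in $y$, and their coefficients of $y^2$ are $m^2$ and $m^2+1$.
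\end{proof}

An exact result needs an estimate that holds in every row and column.

\begin{lemma}\label{lem:track}
Let $a,b\in\cG$ be distinct, and let $\ell$ be a horizontal or vertical line containing neither. There are $O(n^{1-\kappa})$ pairs of grid points $(z,s)$ such that $z\in\ell$, the quadruple $\{a,b,z,s\}$ is cyclic, and $zs$ is not parallel to $ab$.
\end{lemma}

\begin{proof}
Use complex coordinates in which $a=0$, $b=b_1+ib_2$ and $z=x+iy$, where $x\notin\{0,b_1\}$ is fixed. Put $\varphi(z)=\bar z(z-b)$, so that
\[
\re\varphi(z)=x(x-b_1)+y(y-b_2),\qquad \im\varphi(z)=yb_1-xb_2 .
\]
The ratio $\re\varphi/\im\varphi$ is constant on each circle through $0$ and $b$. Hence $\varphi(s)=t\varphi(z)$ for a real $t\ne0$. Moreover $t\neq1$, since $zs$ is not parallel to $ab$. The number $t$ is a multiple of $1/D$, where $D=\gcd(\re\varphi(z),\im\varphi(z))$.

Put $G=n^{1/15}$, and call $z$ exceptional if $D>G$ or $|\re\varphi(z)|<n^2/G^2$. The second inequality holds for $O(n/G)$ values of $y$. As
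\[
b_1^2\re\varphi(z)\equiv x(x-b_1)|b|^2 \pmod{\im\varphi(z)},
\]
the number $D$ is one of the $n^{o(1)}$ divisors of a fixed nonzero integer. If $D$ divides a monic quadratic at distinct integers $y_1,y_2,y_3$, then it divides $(y_1-y_2)(y_2-y_3)(y_3-y_1)$. So each $D>G$ occurs for $O(n/G^{1/3})$ values of $y$. Every $z$ allows $n^{o(1)}$ points $s$. The exceptional $z$ therefore contribute at most $n^{1-1/45+o(1)}$ pairs.

For the other $z$ we have $|t|=O(G^2)$ and $D\le G$, which leaves $O(G^4)$ values of $t$. Fix one. The imaginary part of $\varphi(s)=t\varphi(z)$ says that $s=tz+ub$ with $u$ real. The real part then defines a conic in the $(y,u)$-plane, in which $u^2$ has coefficient $|b|^2\ne0$.

Suppose this conic contains a line. Along it, $s$ is an affine function of $y$, and $\bar s(s-b)=t\bar z(z-b)$ is an identity in $\mathbb C[y]$. By unique factorisation there are constants with $\beta\beta'=t$ such that either
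\[
\bar s=\beta\bar z,\quad s-b=\beta'(z-b),\qquad\text{or}\qquad
\bar s=\beta(z-b),\quad s-b=\beta'\bar z .
\]
In both cases the leading coefficients give $\beta'=\bar\beta$, and the constant terms then give $|\beta|=1$. Thus $t=1$, a contradiction.

So the conic contains no line. Replacing $u$ by a coordinate of $s$ in which $b$ is nonzero, we see from Jarník's bound that it gives $O(n^{2/3})$ pairs. Finally, $G^4n^{2/3}=n^{14/15}$.
\end{proof}

\begin{lemma}\label{lem:count}
\begin{enumerate}[label=(\roman*)]
\item Two distinct points $a,b\in\cG$ extend to a cyclic quadruple by $O(n^{2-\kappa})$ pairs not parallel to $ab$, and by $O(n^2/\|ab\|^2)$ pairs parallel to $ab$.
\item For fixed $k$ and large $n$, each point of $\cG$ lies in $O(n^3/k)$ cyclic quadruples that are not trapezia of modulus at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first bound in (i), sum Lemma~\ref{lem:track} over the columns. The columns through $a$ and $b$ contribute $n^{1+o(1)}$. A parallel pair has $O(n/\|ab\|)$ possible difference vectors. Given the difference, its first point lies on one of two lines of modulus $\|ab\|$.

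For (ii), each non-trapezium through the point has $n^2$ translates in $[0,2n-1]^2$, and a quadruple arises in this way at most four times. So there are $o(n^3)$ of them by Theorem~\ref{thm:HK}. By (i), the trapezia contribute $\sum_{\|v\|>k}O(n^3/\|v\|^3)=O(n^3/k)$.
\end{proof}

\subsubsection{Spread random matchings}

Given nonnegative weights $w$ on a finite set, put $w[J]=\prod_{j\in J}w(j)$. A random subset $R$ is \emph{$w$-spread} if $\PP(J\subseteq R)\le w[J]$ whenever $|J|\le\log^3n$.

We use the theorem of Ehard, Glock and Joos \cite{EGJ} in the following form, which is a special case of \cite[Lemma 2.2]{six}.

\begin{theorem}\label{thm:EGJ}
For $0<\delta<1$ and $r\ge2$ there is an $\varepsilon>0$ such that the following holds for large $\Delta$. Consider an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\varepsilon^2})$ edges. Let at most $\exp(\Delta^{\varepsilon^2})$ sets of edges be given. Then there is a random matching that always contains $(1\pm\Delta^{-\varepsilon})|\cE|/\Delta\pm2\Delta^\delta$ edges of each given set $\cE$, and that contains any $k\le\Delta^\varepsilon$ prescribed edges with probability at most $(2/\Delta)^k$.
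\end{theorem}

\begin{cor}\label{cor:matching}
Consider a multi-hypergraph with $n^{O_*(1)}$ edges of size $O_*(1)$. Let $g$ be a nonnegative weighting of its edges, with total weight at most $1$ at each vertex and $O_*(1/n)$ at each pair of vertices. Given $n^{O_*(1)}$ sets of edges, each of weight $O(n)$, there is a $2g$-spread random matching that always contains $g(\cE)+o(n)$ edges of each given set $\cE$.
\end{cor}

\begin{proof}
Let $\Delta=n^K$ exceed the number of edges. Replace each edge $e$ by $\lfloor\Delta g(e)\rfloor$ copies, and pad the copies to a common size with new private vertices. Apply Theorem~\ref{thm:EGJ} with $\delta=1/(2K)$.
\end{proof}

\begin{lemma}[Upper tail]\label{lem:moment}
Let $R$ be $w$-spread, and let $\cC$ be a family of sets of size at most four, possibly with repetitions. Put $M(J)=\sum_{C\in\cC,\,C\supseteq J}w[C\setminus J]$. If $M(J)=O_*(n^{1-\kappa})$ for all $J\ne\emptyset$, then with probability $1-n^{-\omega(1)}$ at most $2M(\emptyset)+o(n)$ members of $\cC$ lie in $R$.
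\end{lemma}

\begin{proof}
Let $X$ be the number of members in $R$, and put $k=\lfloor\log^2n\rfloor$. Then $\EE X^k\le\sum w[C_1\cup\dots\cup C_k]$, summed over $C_1,\dots,C_k\in\cC$. For every set $U$ of size at most $4k$,
\[
\sum_{C\in\cC}w[C\setminus U]\le\sum_{J\subseteq U,\ |J|\le4}M(J)\le M(\emptyset)+o(n).
\]
Hence $\EE X^k\le(M(\emptyset)+o(n))^k$, and Markov's inequality applies.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Let $\gamma>0$ be a small absolute constant. Choose further constants so that
\[
\gamma\gg 1/h\gg\mu\gg\alpha\gg\zeta\gg1/H,
\]
each sufficiently small in terms of the previous ones, and let $n$ be large.

\subsection{The upper bound}

We recall Thiele's argument, since it dictates the construction.

\begin{prop}[\cite{Thesis}]\label{prop:upper}
If $S\subseteq\cG$ contains no non-degenerate isosceles trapezium with horizontal bases, then $|S|\le(5n-3)/2$.
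\end{prop}

\begin{proof}
The abscissae of $k$ points in a row have at least $2k-3$ different pairwise sums. No sum occurs in two rows, and all sums lie in $[1,2n-3]$. Hence $2|S|-3n\le2n-3$.
\end{proof}

\subsection{Shapes and gadgets}

A \emph{shape} is a bipartite graph without $4$-cycles in which every degree is $2$ or $3$. Its vertex classes are called \emph{columns} and \emph{rows}, and $F^T$ is the shape $F$ with the classes interchanged.

An \emph{$x$-half} of $F$ is a map $\xi$ from its columns to $[0,n-1]$ such that the \emph{values} $\xi(c)$ are distinct, and so are the \emph{sums} $\xi(c)+\xi(c')$ over pairs of columns with a common neighbour. If $F$ has $k$ rows and $E$ edges, there are $2E-3k$ sums. A \emph{$y$-half} $\eta$ is defined in the same way on the rows. Two halves form the \emph{gadget}
\[
(\xi,\eta)=\{(\xi(c),\eta(r)):cr\text{ is an edge of }F\}\subseteq\cG .
\]
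Suppose that in a family of gadgets no value and no sum is used twice on the same axis. Then different gadgets share no horizontal or vertical line, and their union contains no axial quadruple. Our configurations will always have this property.

We need the following shapes.

\begin{itemize}
\item For $k\ge7$ and $0\le j\le k$, the shape $Z(k,j)$ has columns and rows indexed modulo $k$. Column $i$ is adjacent to rows $i$ and $i+1$, and also to row $i+3$ if $0\le i<j$. There are $2k+j$ edges. There is no $4$-cycle, because $\pm1,\pm2,\pm3$ are distinct modulo $k$.

\item The shape $P$ has the nine columns $0,1,2,4,5,6,7,8,12$ and ten rows, with neighbourhoods
\begin{gather*}
\{0,1,2\},\ \{0,4,8\},\ \{4,5,12\},\ \{6,7,8\},\\
\{0,5\},\ \{1,5\},\ \{1,6\},\ \{2,8\},\ \{4,7\},\ \{6,12\}.
\end{gather*}
The identity map $\xi_0$ is an $x$-half of $P$. Its values represent every residue modulo $9$, and its sums are exactly $1,2,\dots,18$. Column $2$ has degree two. We call it the \emph{port}, and use the same word for its value in a half.

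\item The shape $A$ consists of two copies of $P$ and a new row adjacent to both ports.

\item The shape $B$ consists of two copies of $P$, a new column, and two new rows. Each new row is adjacent to the new column and to a different port.
\end{itemize}
The numbers of columns, rows and edges of $P$, $A$, $B$ are $(9,10,24)$, $(18,21,50)$ and $(19,22,52)$. Put $\cF=\{P,A,B,P^T,A^T,B^T\}$.

\subsection{Block-uniform random gadgets}

\subsubsection{Minkowski sums}

Call a direction \emph{special} if its modulus is at most $5$. The special directions split into perpendicular pairs $u_i,v_i$, $0\le i\le d$, where $u_0=(1,0)$ and $v_0=(0,1)$.

Take vertex-disjoint shapes $F_0,\dots,F_k$ with $k\le d$, a \emph{position} $p\in\mathbb Z^2$, and an integer \emph{label} $\lambda(\cdot)$ for every vertex. Consider the points
\begin{equation}\label{eq:sum}
p+\sum_{i=0}^k\bigl(\lambda(c_i)u_i+\lambda(r_i)v_i\bigr),\qquad c_ir_i\text{ an edge of }F_i .
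\end{equation}
Two cases will be used. If $k=0$, we obtain a \emph{plain gadget} of shape $F_0$. If $k=d$, $F_0=Z(8,4)$ and every other $F_i$ is a copy of $Z(7,0)$, we obtain a \emph{product gadget}.

Regard $p$ and the labels as variables for the moment. Two of the points lie identically on a line of direction $u_i$ exactly when they differ only in $c_i$. The same holds for $v_i$ and $r_i$, and no other fixed direction occurs in this way. So a product gadget has the shape of $14^d$ disjoint copies of $Z(8,4)$, and each special oblique line meeting it contains exactly two of its points.

The \emph{resources} of \eqref{eq:sum} are the lines of modulus at most $H$ through its points, and the perpendicular bisectors of the pairs of its points on these lines. Lines and bisectors are regarded as different kinds of resource. The vertical resources are the values and sums on the $x$-axis, the sum $\sigma$ corresponding to the bisector $x=\sigma/2$. The horizontal resources are those on the $y$-axis. A resource with normal $u$ has an equation $\langle u,X-p\rangle=L(\lambda)$, where $L$ is a linear form.

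\begin{lemma}\label{lem:generic}
Different parallel resources have different forms $L$. No four of the points \eqref{eq:sum} lie on a circle or a line identically in the labels.
\end{lemma}

\begin{proof}
For two lines the first claim holds by definition. Consider the bisector of a pair of direction $u_i$; the case of $v_i$ is symmetric. Its form involves exactly two column labels of $F_i$, while the form of a line parallel to it involves only one. These two columns determine their common row. The form also involves $\lambda(c_j)$ and $\lambda(r_j)$ for each $j\neq i$, as $u_i$ is perpendicular to neither $u_j$ nor $v_j$. Hence it determines the pair.

Now take four of the points. If some label occurs in just one of them, varying it moves that point along a line and fixes the others. The quadruple could then be identically cyclic only if all four points lay identically on this line. This is impossible, since degrees are at most three.

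Otherwise, consider the edges of $F_i$ used by the four points. They form a forest in which every pendant edge is used at least twice. So either one edge is used four times, or two edges split the points into two pairs. As the points are distinct, two indices $i\ne j$ give different splittings. In each of $F_i$ and $F_j$, give the label $1$ to a vertex lying on just one of the two edges, and set all other labels to $0$. The points become a non-degenerate parallelogram that is not a rectangle, and this is not cyclic.
\end{proof}

\subsubsection{The distribution}

Put $m_0=\lfloor\mu n\rfloor$ and $I=[9m_0+4,\,n-5-9m_0]$. Choose the labels independently and uniformly from $[1,2\lceil\zeta n\rceil]$. Let $I_1\subseteq I$ be an interval of size $n_1=|I|-O(\zeta n)$, divisible by $5$, such that for $p\in I_1^2$ all coordinates in \eqref{eq:sum} lie in $I$ at distance more than $100$ from its ends.

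Divide $I_1^2$ into $25$ equal square blocks. Independently of the labels, let $p$ equal each point of block $(i,j)$ with probability $5W_{ij}/(14n_1^2)$, where
\[
W=\begin{pmatrix}0&5&4&5&0\\5&2&0&2&5\\4&0&6&0&4\\5&2&0&2&5\\0&5&4&5&0\end{pmatrix}
\]
is the matrix of Kovács, Nagy and Szabó. Both coordinates of $p$ are uniform on $I_1$. By \cite[Lemma 3.4]{KNS}, $p$ lies on any given oblique line with probability at most $(5/7+o(1))/n_1$. For a line of modulus at least $6$, the bound $W_{ij}\le6$ improves this to $(5/14+o(1))/n_1$.

A \emph{type} is one of the following: the product gadget, a plain gadget of a given shape, or an $x$-half or $y$-half of a given shape. We allow the shapes in $\cF$ and the shapes $Z(k,j)$ with $k<7+8\cdot14^d$. A \emph{sample} is a type together with a position and labels. A half is sampled as a plain gadget, but keeps only its own values and sums as resources. Let $\nu_t$ be the distribution of the samples of type $t$. It has the following properties.

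\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Each value of the sample equals a given number with probability at most $1/n_1$. Each sum does so with probability at most $1/(2n_1)$, because its parity is uniform and independent of $p$.
\item\label{D2} A product gadget with $E$ points uses a given oblique resource with probability at most $(5/14+o(1))E/n_1$. Indeed, it has $E/2$ lines and $E/2$ bisectors in each special oblique direction, and $E$ lines in each non-special direction. For a plain gadget the probability is $O(E/n)$.
\item\label{D3} Two given resources are both used with probability $O_*(n^{-2})$. Indeed, by Lemma~\ref{lem:generic}, they impose two independent linear equations on $(p,\lambda)$.
\end{enumerate}

Call a sample \emph{regular} if its formally distinct points and resources remain distinct, it has no cyclic quadruple, and the coordinates of any two of its horizontal or vertical resources differ by more than $100$. For a half, these conditions refer to the whole gadget. By Lemma~\ref{lem:generic}, a sample is regular with probability $1-O_*(1/n)$.

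\subsection{Ports and reserved resources}

We first set aside some halves of $P$, called \emph{port halves}. Take $\xi_0+9j$ for $0\le j<m_0$, and their images under $x\mapsto n-1-x$. These use the smallest $18m_0$ and the largest $18m_0$ sums in $[1,2n-3]$, and all but eight of the values outside $I$.

Next, mark each $j\in[0,n-1]$ independently with probability $\mu$. Take $\xi_0+j$ as a port half if $j$ is marked, no other mark is within distance $12$ of $j$, and $[j,j+12]\subseteq I$. No value or sum is used twice. Let $m$ be the total number of port halves.

Finally, \emph{reserve} each sum with probability $\alpha$ and each special oblique line with probability $1/100$, all independently. We use the same port halves and reserved sums on both axes. On the $y$-axis the port halves are halves of $P^T$.

A resource is \emph{available} if it is neither reserved nor used by a port half. Put $\mu'=\mu(1-\mu)^{24}$ and $q=1-9\mu'$. A resource $\rho$ of a sample is available with probability $q_\rho$, which is $q$ for a value, $(1-\alpha)q$ for a sum, $99/100$ for a special oblique line, and $1$ otherwise. Within a regular sample these events are independent. Define
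\[
\nu_t'(e)=\nu_t(e)\Big/\prod_{\rho\in e}q_\rho
\]
if $e$ is regular and all its resources are available, and $\nu'_t(e)=0$ otherwise. Then $\nu'_t(e)=O(\nu_t(e))$. We write $\nu_t(\rho)$ and $\nu'_t(\rho)$ for the mass of the samples that use $\rho$.

We also prepare the switchings. Let $\xi,\eta$ be an $x$-half and a $y$-half of $F\in\cF$. For a plain gadget $e=(\xi',\eta')$ of shape $F$, put
\[
N(e)=(\xi,\eta')\cup(\xi',\eta).
\]
The vertical lines given by $\xi$ and the horizontal lines given by $\eta$ are the \emph{tracks}. Each point of $N(e)$ lies on a track, and its other, \emph{free}, coordinate is a value of $e$. We call $e$ a \emph{partner} of $(\xi,\eta)$ if
\begin{enumerate}[label=(\alph*)]
\item $N(e)$ has no non-axial cyclic quadruple, no three points on an oblique line, and no two points on an oblique line of modulus at most $h$; and
\item every special oblique line meeting $N(e)$ is reserved.
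\end{enumerate}

\begin{lemma}\label{lem:reserve}
The marks and reservations can be chosen so that the following hold.
\begin{enumerate}[label=(\roman*)]
\item $m=O(\mu n)$ and $q|I|=n-9m+o(n)$.
\item For each $x\in[0,n-1]$ there are $\Omega(\alpha\mu n)$ ports $a$ such that $x+a$ is reserved and is not used by a port half.
\item Each $\sigma$ with $18m_0<\sigma<2n-2-18m_0$ is the sum of $\Omega(\mu^3n)$ disjoint pairs of ports.
\item Each $\nu_t'$ has total mass $1+o(1)$, and $\nu'_t(\rho)\le\nu_t(\rho)/q_\rho+o(1/n)$ for all $\rho$.
\item For every $F\in\cF$ and all halves $\xi,\eta$ of $F$, the partners of $(\xi,\eta)$ have $\nu'_t$-mass $\Omega(1)$, where $t$ is the plain gadget of shape $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check the expectations. This is immediate for (i) and (iv). For (ii), use the $a$ between $n/3$ and $2n/3$ with $|x-a|>200$.

For (iii), suppose first that $\sigma\le27m_0$. There are $\Omega(\mu n)$ ports $a\le8m_0$, and each $\sigma-a$ is a port with probability $\mu'$. The case $\sigma\ge2n-2-27m_0$ is symmetric. For any other $\sigma$, each pair $\{a,\sigma-a\}$ with $100<\sigma/2-a<4m_0$ consists of two ports with probability $\mu'^2$.

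For (v), condition on the position of $e$. Its values are then independent and uniform on intervals of size at least $\zeta n$. Points on an oblique line have different free coordinates. Together with Lemma~\ref{lem:slide}, this shows that (a) fails with probability $O_*(1/n)$. The probability that a special oblique line meets both $e$ and $N(e)$ is also $O_*(1/n)$. For every other $e$, condition (b) has probability $\Omega(1)$ and is independent of the availability of the resources of $e$.

There are $O(n)$ independent random choices. Each changes the counts in (i)--(iii) by $O(1)$, and it changes the total masses in (iv) and the masses in (v) by $O_*(1/n)$. For $\nu'_t(\rho)$, first fix the choices that decide whether $\rho$ is available. The conditional mean is at most $\nu_t(\rho)/q_\rho$, and by \ref{D3} each other choice has effect $O_*(n^{-2})$. The bounded differences inequality \cite{McD} and a union bound over $n^{O(1)}$ conditions finish the proof.
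\end{proof}

From now on the marks and reservations are fixed.

\subsection{A nearly complete packing}

\subsubsection{The plan and its fractional version}

Put
\[
k_A=\lceil3\alpha n\rceil,\qquad k_B=\lceil\alpha^2n\rceil,\qquad k_P=m-2k_A-2k_B,
\]
and $n_F=\lceil\gamma n\rceil+k_F$ for $F\in\{P,A,B\}$. The final set will consist of the following gadgets:
\begin{enumerate}
\item $n_F$ of shape $F$ and $n_F$ of shape $F^T$, for each $F\in\{P,A,B\}$;
\item $n_P+5n_A+3n_B$ of shape $Z(7,3)$;
\item as many product gadgets as will leave $k_0$ of the $n$ columns unaccounted for, where $7\le k_0<7+8\cdot14^d$;
\item one of shape $Z(k_0,\lfloor(k_0-3)/2\rfloor)$.
\end{enumerate}
These have $n$ columns and $n$ rows in total. Five times the number of columns minus twice the number of edges equals $-1$, $-5$ and $-3$ for $P\sqcup P^T$, $A\sqcup A^T$ and $B\sqcup B^T$. It equals $1$ for $Z(7,3)$, $0$ for a product gadget, and $3$ or $4$ for the last gadget. Hence the plan has exactly $\lfloor(5n-3)/2\rfloor$ points, and it needs $2n-3$ or $2n-4$ sums on each axis.

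For each $F\in\{P,A,B\}$, we postpone the $x$-halves of $k_F$ copies of $F$ and the $y$-halves of $k_F$ copies of $F^T$. What remains of the plan is a list of gadgets and halves, with $s_t$ items of type $t$, say. On each axis the postponed halves need
\begin{equation}\label{eq:postponed}
9m+k_B\ \text{ values}\qquad\text{and}\qquad 18m+k_A+2k_B\ \text{ sums}.
\end{equation}

For a sample $e$ of type $t$, put $g(e)=(s_t+\zeta n)\nu'_t(e)$. The samples of positive weight are the edges of a multi-hypergraph on the available resources.

\begin{lemma}\label{lem:load}
The total $g$-weight is at most $1$ at each resource, and $O_*(1/n)$ at each pair of resources.
\end{lemma}

\begin{proof}
The second claim follows from \ref{D3}. By \ref{D1}, \eqref{eq:postponed} and Lemma~\ref{lem:reserve}(i),(iv), the weights at a value and at a sum are at most
\begin{align*}
\frac{n-9m-k_B}{n-9m}+O(\zeta)&\le1-\alpha^2+O(\zeta),\\
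\frac{2n-18m-k_A}{2(1-\alpha)(n-9m)}+O(\zeta)&\le\frac{1-3\alpha/2}{1-\alpha}+O(\zeta),
\end{align*}
respectively. The plan has at most $5n/2$ points in product gadgets and $O(\gamma n)$ points in the others. By \ref{D2}, the weight at an oblique resource is at most
\[
\frac{100}{99}\left(\frac5{14}\cdot\frac52+O(\gamma)\right),
\]
where the implied constant does not depend on $\gamma$. All three bounds are less than $1$.
\end{proof}

By Lemma~\ref{lem:reserve}(v), there is an absolute constant $\theta>0$ such that the partners of every $(\xi,\eta)$ have $g$-weight at least $3\theta n$. Corollary~\ref{cor:matching} gives a $2g$-spread random matching $\cM$. It always has $s_t+\zeta n+o(n)$ members of each type $t$, and at least $2\theta n$ partners of every $(\xi,\eta)$.

If two points of $\cM$ lie on a line of modulus at most $H$, then they belong to one gadget and the line is special. No other pair of points on such a line has the same bisector. Thus the points of $\cM$ contain no trapezium of modulus at most $H$.

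\subsubsection{The remaining cyclic quadruples}

Let $\cO$ be the set of \emph{objects}, namely the grid points and the gadget samples of positive weight. Give them the weights
\[
w(z)=C_0/n,\qquad w(e)=2g(e),
\]
where $C_0$ is a sufficiently large absolute constant. If $e$ has labels $\lambda$, then
\begin{equation}\label{eq:translate}
w(e)=O(1/n)\cdot\PP(\lambda),
\end{equation}
whatever its position. In particular, the gadgets through a point $z$ have total weight at most $w(z)/2$.

A \emph{completion} of a set $U\subseteq\cG$ is a cyclic quadruple $Q\supseteq U$, together with distinct objects that \emph{supply} the points of $Q\setminus U$. Here a point supplies itself, and a gadget supplies two or three of its points. The weight of a completion is the product of the weights of its objects.

\begin{lemma}\label{lem:weights}
The following total weights are bounded as stated.
\begin{enumerate}[label=(\roman*)]
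\item The completions of three points have weight $O(1)$, and at most $n^{-1+o(1)}$ if the points are not collinear.
\item The completions of $\{a,b\}$ by a pair parallel to $ab$ have weight $O(1/\|ab\|)$. Its other completions have weight $O(n^{-\kappa})$.
\item For fixed $k$, the completions of one point that are not trapezia of modulus at most $k$ have weight $O(1/k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the numbers of grid points on a line and on a circle. In (ii) and (iii), Lemma~\ref{lem:count} handles the completions supplied by points alone. When a gadget is involved, we fix its type, its labels and the choice of the points it supplies. We then count positions and apply \eqref{eq:translate}.

For (ii), let the gadget supply $z$ and $s$. If $zs$ is parallel to $ab$, the position lies on one of two lines of modulus $\|ab\|$. Otherwise, let $X$ and $Y$ be the signed distances from the crossing point of $ab$ and $zs$ to the midpoints of the two pairs. These are affine coordinates for the position, and \eqref{eq:chords} reads
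\[
4(X^2-Y^2)=|a-b|^2-|z-s|^2 .
\]
If the right-hand side is nonzero, there are $O(n^{2/3})$ positions. It vanishes for a set of labels of probability $O_*(1/n)$, and then there are $O(n)$ positions.

For (iii), translate the given point instead of the gadget. Suppose the gadget supplies two points. By Lemma~\ref{lem:count}(i), applied in a grid of side $2n$, there are $O(n^{2-\kappa}+n^2/k^2)$ choices of the position and the last point. If the gadget supplies three points, there are $n^{o(1)}$ positions, or $O(n/k)$ if these points are collinear.
\end{proof}

\begin{prop}\label{prop:packing}
With probability at least $1/2$, we can delete $O(\zeta n)$ members of $\cM$ so that exactly $s_t$ members of each type $t$ remain, and their points contain no cyclic quadruple.
\end{prop}

\begin{proof}
A cyclic quadruple in $\cM$ meets at least two gadgets, and is not a trapezium of modulus at most $H$. Either some gadget contributes exactly one of its points, or two gadgets contribute two points each. The gadgets have total weight $O(n)$, and $\cM$ is $2g$-spread. By parts (iii) and (ii) of Lemma~\ref{lem:weights}, the expected number of cyclic quadruples is therefore $O(n/H)$.

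So with probability at least $1/2$ there are at most $\zeta n/2$ of them. Delete a gadget from each, and then delete the surplus members of each type.
\end{proof}

\subsection{Completing the packing}

Suppose the conclusion of Proposition~\ref{prop:packing} holds. The deletions, and all other choices before the switchings, are made by a fixed rule, so they depend only on $\cM$.

\subsubsection{Absorbing the unused values and sums}

We build the postponed halves on the $x$-axis; the $y$-axis is treated in the same way. By \eqref{eq:postponed}, exactly $k_B$ values are used neither by the packing nor by a port half. The number of such sums is $k_A+2k_B$ or $k_A+2k_B+1$.

For each unused value $x$ in turn, choose two fresh ports $a,b$ such that $x+a$ and $x+b$ are reserved and still unused. Lemma~\ref{lem:reserve}(ii) allows this, since earlier choices exclude only $O(\alpha^2n)$ ports. The two port halves and $x$ form an $x$-half of $B$.

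Then take $k_A$ of the remaining sums, and write each in turn as the sum of two fresh ports. Lemma~\ref{lem:reserve}(iii) allows this, since only $O(\alpha n)$ ports are ever taken. Each such pair of port halves forms an $x$-half of $A$. Exactly $k_P$ port halves are left.

We now have every half in the plan, and no value or sum is used twice. It remains to deal with the $O(\mu n)$ halves that do not yet belong to gadgets. Arrange them in an ordered list of pairs $(\xi,\eta)$, each consisting of an $x$-half and a $y$-half of the same shape.

\subsubsection{Switching}

Process the list in order. For the pair $(\xi,\eta)$, consider its partners $e\in\cM$ that are still present. Such a partner is \emph{admissible} if replacing $e$ by $N(e)$ leaves the current point set free of cyclic quadruples. If fewer than $\theta n$ partners are admissible, the process fails. Otherwise, choose an admissible $e$ uniformly at random and make the replacement. This changes only the way in which halves are paired, so it cannot create an axial quadruple.

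Call the points of the gadgets of $\cM$ \emph{original}, and the points added by switchings \emph{inserted}. A \emph{cluster} is a gadget of $\cM$, or a set $N(e)$ added at some step.

\begin{lemma}\label{lem:spread}
Let $e_1,\dots,e_j$ be distinct gadget samples and $z_1,\dots,z_k$ be points, where $j+k\le\log^3n$. Consider the event that every $e_i$ is in $\cM$ and that $z_1,\dots,z_k$ lie in $k$ different clusters, none of which is an $e_i$. Its probability is at most $\prod w(e_i)\prod w(z_i)$.
\end{lemma}

\begin{proof}
Condition on $\cM$. A point lies on a vertical track at no more than one step, and on a horizontal track at no more than one step. In each case its free coordinate determines the partner that would insert it. That partner is chosen with conditional probability at most $1/(\theta n)$. So $l$ given points are inserted at $l$ different steps with probability at most $(2/(\theta n))^l$.

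Now sum over which of the $z_i$ are inserted, and over the distinct gadgets containing the others. As $\cM$ is $2g$-spread, each $z_i$ contributes a factor of at most $2/(\theta n)+w(z_i)/2\le w(z_i)$.
\end{proof}

\begin{prop}\label{prop:switch}
The probability that the switching process is started and fails is $o(1)$.
\end{prop}

\begin{proof}
We first note two events of probability $1-o(1)$.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} For all $a,b,\ell$ as in Lemma~\ref{lem:track}, fewer than $400$ clusters contain the point $s$ of a pair $(z,s)$ counted there.
\item\label{E2} Take $a,b,\ell$ as above, a horizontal or vertical line $\ell'$, and two vertices of a shape $F\in\cF$. The values of a gadget of shape $F$ at these vertices, taken as free coordinates, define a pair $(z,s)\in\ell\times\ell'$. For all such choices, fewer than $400$ gadgets of $\cM$ give a pair counted in Lemma~\ref{lem:track}.
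\end{enumerate}
Indeed, the points in \ref{E1} have total weight $O(n^{-\kappa})$. The gadgets in \ref{E2} have total weight $O_*(n\cdot n^{1-\kappa}\cdot n^{-2})=O_*(n^{-\kappa})$. By Lemma~\ref{lem:spread}, each of the $O(n^6)$ conditions fails with probability $O_*(n^{-8})$.

Assume both events hold, and consider a step with pair $(\xi,\eta)$. At least $2\theta n-O(\mu n)$ partners are still present. An inadmissible partner $e$ creates a non-axial cyclic quadruple $Q$. Call its points in $N(e)$ \emph{new} and the others \emph{old}. There are one, two or three new points.

We shall use three facts. No old point lies on a track. The current set has at most three points on each line. A point on one of the $O(1)$ tracks is new for $O(1)$ present partners. There are three cases.

\smallskip
\noindent\emph{Case 1: $Q$ has exactly one new point and is a trapezium of modulus at most $h$.}
Let its parallel pairs be $zs$ and $ab$, where $z$ is new and lies on the track $\ell$. Their direction is oblique.

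If the direction is special, the line $zs$ is reserved, so $s$ is inserted. There are $O(\mu n)$ choices of $s$, each giving $O(1)$ choices of $z$.

If it is not special, then $a$ and $b$ are not both original. So there are $O(h^2\mu n)$ choices of $a,b$. The point $s$ lies on the line $ab$, or on the mirror image of $\ell$ in the bisector of $ab$. This leaves $O(1)$ choices of $s$ and $z$. In total, Case 1 excludes $O(h^2\mu n)$ partners.

\smallskip
\noindent\emph{Case 2: two old points $a,b$ of $Q$ were inserted at the same step.}
There are $O(\mu n)$ such pairs, and we show that each excludes $O(1)$ partners. Write $Q=\{a,b,z,s\}$, where $z$ is new and lies on the track $\ell$.

Suppose $s$ is old. It has $O(1)$ possible positions, by the reflection argument of Case 1 if $zs$ is parallel to $ab$, and by \ref{E1} otherwise. Each allows at most two points $z\in\ell$.

Suppose $s$ is new, on the track $\ell'$. If $z$ and $s$ share their free coordinate, apply Lemma~\ref{lem:slide}. If they do not, and $zs$ is not parallel to $ab$, apply \ref{E2}. Finally, if $zs$ is parallel to $ab$, then $\|ab\|>h$ because $e$ is a partner. The line $ab$ and the mirror image of $\ell$ are then both oblique, and each meets $\ell'$ only once.

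\smallskip
\noindent\emph{Case 3: all other quadruples.}
For any halves $\xi,\eta$ of a shape in $\cF$, define a \emph{conflict} to be a partner $e\in\cO$ together with a completion of one, two or three points of $N(e)$ by objects other than $e$, such that
\begin{itemize}
\item the quadruple is not axial, and the supplied points are off the tracks;
\item if only one point of $N(e)$ is used, the quadruple is not a trapezium of modulus at most $h$.
\end{itemize}
Each conflict gives a set of at most four objects, including $e$. We check the hypothesis of Lemma~\ref{lem:moment} for this family.

By Lemma~\ref{lem:weights} and condition (a) on partners, the relevant completions for each $e$ have weight $O(1/h)$. Hence
\begin{equation}\label{eq:mean}
M(\emptyset)=O(n/h).
\end{equation}
Now let $J\ne\emptyset$. In a conflict containing $J$, let $U$ consist of the new points and the points supplied by $J$. The conflicts with $e\in J$ allow $O(1)$ sets $U$, and contribute $O(1)$ to $M(J)$ by Lemma~\ref{lem:weights}. In the other conflicts, $U$ contains both a new point and a point supplied by $J$, and we must also sum over $e$. Recall that the gadgets with $k$ prescribed free coordinates have weight $O_*(n^{1-k})$.
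\begin{itemize}
\item If $|U|=4$, the contribution is $O_*(1)$ by Lemma~\ref{lem:slide}.
\item If $|U|=3$, the gadgets $e$ for which $U$ lies on an oblique line have weight $O_*(1)$. By Lemma~\ref{lem:weights}(i), the contribution is at most $n^{o(1)}$.
\item If $U=\{z,s\}$ with $z$ new, then the points $z$ of a track give distinct directions $zs$. Hence $\sum_z1/\|zs\|=O(\sqrt n)$. By Lemma~\ref{lem:weights}(ii), the contribution is $O_*(n^{1-\kappa})$.
\end{itemize}
So $M(J)=O_*(n^{1-\kappa})$.

We now sample from the clusters to obtain a spread set, a device also used in \cite{six}. After the process ends, toss a fair coin for each cluster. On heads, put a uniformly random point of the cluster into $R$. On tails, put the cluster itself into $R$ if it is a gadget of $\cM$. By Lemma~\ref{lem:spread}, the set $R\subseteq\cO$ is $w$-spread. Lemma~\ref{lem:moment} and \eqref{eq:mean} show that, with probability $1-o(1)$, the set $R$ contains $O(n/h)$ conflicts for each of the $n^{O(1)}$ pairs $(\xi,\eta)$.

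Suppose that at some step Case 3 excludes at least $\theta n/2$ partners. Choose a quadruple for each. Any two of its old points that share a cluster are original, so the quadruple gives a conflict whose objects come from different clusters. Clusters have bounded size, so this conflict lies in $R$ with conditional probability $\Omega(1)$. We have chosen between $\theta n/2$ and $n$ conflicts. Hence, with conditional probability $\Omega(1)$, the set $R$ contains $\Omega(n)$ of them. These constants are absolute and $h$ is large. The supposition therefore has probability $o(1)$.

\smallskip
Outside events of total probability $o(1)$, every step thus has at least
\[
2\theta n-O(h^2\mu n)-\theta n/2\ge\theta n
\]
admissible partners.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{prop:packing} and~\ref{prop:switch}, the construction succeeds with probability at least $1/2-o(1)$. It then produces gadgets of exactly the shapes in the plan. Their union has $\lfloor(5n-3)/2\rfloor$ points and no cyclic quadruple. Proposition~\ref{prop:upper} gives the matching upper bound.
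\end{proof}

\section{Concluding remarks}\label{sec:end}

We have not estimated $n_0$, and the value given by the proof is enormous. It would be interesting to know from which $n$ onwards Thiele's bound is attained. For an $m\times n$ grid with $2\le m\le n$, the bound of three points per row and the argument of Proposition~\ref{prop:upper} give $\min\{3m,(3m+2n-3)/2\}$. One may ask whether this is also exact, up to rounding, when $m$ is large.

Both the deletion and the switchings depend on the convergence of $\sum_v\|v\|^{-3}$ in Lemma~\ref{lem:count}(ii). For collinear triples the corresponding series is $\sum_v\|v\|^{-2}$, which diverges, as pointed out in \cite{six}. This is why the method does not apply to the no-three-in-line problem.

\end{document}
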